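\documentclass[11pt,fleqn]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\newcommand{\bigO}{\mathcal O}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Multi-critical two-matrix models:\\
classification of singular points and Painlev\'e universality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

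\begin{abstract}
We consider the Hermitian two-matrix model
$Z_{n,N}^{-1}e^{-N\Tr(V(A)+W(B)-AB)}dA\,dB$ with two arbitrary confining
polynomial potentials. We show that every zero of the limiting eigenvalue density
belongs to a short explicit list of types. The spectral curve has ramification
index at most six at such a point, the only vanishing exponent with denominator
larger than four is $2/5$, and the Ising exponent $4/3$ never occurs. At the
singular points where exactly two sheets of the curve meet, we prove that the
multi-scaling limits of the correlation kernel are the kernels of the Painlev\'e II
and Painlev\'e I hierarchies. This holds for every order of vanishing and requires
no assumption on the rest of the spectrum. The proof uses neither an equilibrium
problem nor a global parametrix: a local $2\times2$ Riemann--Hilbert problem is
split off from the differential system for the biorthogonal polynomials, and the
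matching condition is obtained from the maximum principle.
\end{abstract}

\section{Introduction and statement of results}

\subsection{The two-matrix model}

Let $V$ and $W$ be real polynomials of positive even degree with positive leading
coefficients, not both quadratic. We study the probability measure
\begin{equation}\label{model}
 Z_{n,N}^{-1}\,e^{-N\Tr(V_N(A)+W_N(B)-AB)}\,dA\,dB
\end{equation}
on pairs of $n\times n$ Hermitian matrices. Throughout, $n,N\to\infty$ with
$n/N\to1$, and $V_N,W_N$ are real polynomials of the same degrees as $V,W$ that
converge to $V,W$. There are monic polynomials $p_j,q_j$ of degree $j$ and
constants $h_j>0$ with
\[
 \langle p_j,q_k\rangle:=\iint p_j(x)q_k(y)e^{-N(V_N(x)+W_N(y)-xy)}dx\,dy
 =h_k\delta_{jk},
\]
see \cite{EMc}. The eigenvalues of $A$ form a determinantal process \cite{EM} with
kernel
\begin{equation}\label{kernel}
 K_{n,N}(x,x')=\sum_{k=0}^{n-1}p_k(x)Q_k(x'),\quad
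 Q_k(x)=\frac1{h_k}\int q_k(y)e^{-N(V_N(x)+W_N(y)-xy)}dy.
\end{equation}

For $n=N$ and fixed potentials of degree at least four, Guionnet
\cite[Theorem 1.1]{G} proved that the spectral measures of $A$ and $B$ converge
almost surely to deterministic measures $\mu_1,\mu_2$ with compact supports
$S_1,S_2$. If one potential is quadratic this is classical, since one matrix then
follows a one-matrix model and the other is a Gaussian perturbation of a multiple
of it. Put $G_i(x)=\int(x-s)^{-1}d\mu_i(s)$ and
\[
 Y(x)=V'(x)-G_1(x),\qquad X(y)=W'(y)-G_2(y).
\]
Finitely many mixed moments of \eqref{model} determine the real polynomial
\begin{multline}\label{EN}
 E_N(x,y)=(V_N'(x)-y)(W_N'(y)-x)+\frac nN\\
 -\frac1N\,\EE\Tr\left(\frac{V_N'(x)-V_N'(A)}{x-A}\,
 \frac{W_N'(y)-W_N'(B)}{y-B}\right).
\end{multline}
Our starting point is the master loop equation of Eynard \cite{E}, in the
following form.

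\begin{proposition}\label{prop:curve}
$E_N$ converges to an irreducible polynomial $E$, and $E(x,Y(x))=E(X(y),y)=0$.
\end{proposition}

The set $\Sigma=\{E=0\}\subset\C^2$ is the spectral curve. The leading coefficient
of $E$ in $y$ is constant. Hence $Y$ has continuous boundary values $Y_\pm$ on
$\R$, the set $S_1$ is a finite union of intervals, and $\mu_1$ has the density
$\rho=\pi^{-1}\Im Y_+$.

\subsection{Singular points}

In the one-matrix model the density vanishes with an exponent $2k$ at interior
zeros and $2k+\frac12$ at endpoints \cite{DKMc}. At a quadratic zero the double
scaling limit is governed by the Hastings--McLeod solution of Painlev\'e II. This
was proved by Bleher and Its \cite{BI}, by Claeys and Kuijlaars \cite{CK}, and,
with an additional spectral singularity, by Claeys, Kuijlaars and Vanlessen
\cite{CKV}. Singular endpoints lead to the Painlev\'e I hierarchy \cite{CV,DDL}.

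The two-matrix model is expected to have many more critical points. On a formal
level it produces every rational exponent and every minimal model coupled to
gravity \cite{DKK}. The classification of its singular points and of the local
correlations near them is singled out as an open problem in the survey \cite{D}.
The steepest descent analysis has been carried out for even $V$ and even quartic
$W$ \cite{DKM}, and in the quadratic/quartic case it revealed a new critical
kernel \cite{DG}. The Ising point of the quartic model, which is reached by
analytic continuation in the coupling, is studied in \cite{DHL}. For the external
source model with two source eigenvalues, whose curve is cubic, the possible
exponents were determined in \cite{MS}, and a multi-critical point is analyzed in
\cite{WX}.

Let $x_0\in S_1$ with $\rho(x_0)=0$, so that $y_0=Y_+(x_0)$ is real. The graph of
$Y$ over a small upper half-disk at $x_0$ lies on one local branch of $\Sigma$.
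Let $q$ and $p$ be the orders of vanishing of $x-x_0$ and $y-y_0$ in a local
parameter of that branch. We say that $\rho$ has exponent $\kappa$ on one side of
$x_0$ if $\rho(x)\sim c|x-x_0|^\kappa$ there, with $c>0$.

\begin{theorem}\label{thm:class}
Let $x_0\in S_1$ be a zero of $\rho$.
\begin{itemize}
\item[\rm(a)] The pair $(q,p)$ and the exponents of $\rho$ are as in one of the
following rows. Here $j,k$ are positive integers, and the two sides of an interior
point may be taken in either order.
\begin{center}\rm
\begin{tabular}{lll}
position of $x_0$ & $(q,p)$ & exponents\\ \hline
interior point & $(1,1),(1,2),(1,3)$ & $2k$ and $2k$\\
 & $(2,1)$ & $1/2$ and $k-1/2$\\
 & $(3,1),(6,2)$ & $1/3$ and $1/3$\\
 & $(5,2)$ & $2/5$ and $2/5$\\
 & $(4,2)$ & $1/2$ and $j/4$, with $j\ge3$ odd\\
 & $(2,2)$ & $3/2$ and $j/2$, with $j\ge3$\\
 & $(3,3)$ & $5/3$ and $5/3$\\
 & $(4,4)$ & $3/2$ and $j/4$, with $j\ge7$ odd\\ \hline
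endpoint & $(2,p)$, $p\le6$ & $j/2$, with $j\ge p$ odd\\
 & $(4,2)$ & $1/2$\\
 & $(3,2)$ & $2/3$\\
 & $(3,3)$ & $j/3$, with $j\ge7$, $3\nmid j$\\
 & $(4,4)$ & $3/2$
\end{tabular}
\end{center}
\item[\rm(b)] If $y_0$ is a root of $E(x_0,\cdot)$ of multiplicity exactly two,
then $x_0$ is an interior point with exponent $2k$, $k\ge1$, or an endpoint with
exponent $2k+\frac12$, $k\ge0$.
\item[\rm(c)] The pairs $(5,2)$ and $(6,2)$ occur. Thus the bound $q\le6$ is sharp
and the exponent $2/5$ is attained.
\end{itemize}
\end{theorem}

\begin{remark}
The minimal model with coprime indices $P>Q$ corresponds to a branch on which two
suitable affine coordinates vanish to the orders $Q$ and $P$. Then $Q=\min(p,q)$.
The proof shows that in the rows $(4,4)$ these orders are $4$ and $6$. So a
convergent Hermitian model can only realize $Q\le3$, and it cannot realize any of
the unitary models $(4,3),(5,4),\dots$.
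\end{remark}

\begin{remark}
Part (a) gives necessary conditions. We do not decide whether every entry of the
table occurs.
\end{remark}

\subsection{Painlev\'e kernels}

Let $k\ge1$. A \emph{phase} of order $\kappa=2k$ (interior case) or
$\kappa=2k+\frac12$ (endpoint case) is a function given in the upper half-plane by
\begin{equation}\label{phase}
 \theta(\zeta)=i\sum_{j=1}^{2k+1}t_j\zeta^j
 \qquad\text{or}\qquad
 \theta(\zeta)=\sum_{j=0}^{2k+1}t_j\zeta^{j+1/2},
\end{equation}
respectively, with real $t_j$ and $t_{2k+1}>0$. We extend it by
$\theta(\bar\zeta)=\overline{\theta(\zeta)}$, write
$\sigma_3=\operatorname{diag}(1,-1)$, and consider the following Riemann--Hilbert
(RH) problem.

\subsubsection*{RH problem for $\Psi$:}
\begin{itemize}
\item[(a)] $\Psi:\C\setminus\R\to SL_2(\C)$ is analytic, with continuous boundary
values.
\item[(b)] $\Psi_+=\Psi_-\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$
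on $\R$.
\item[(c)] As $\zeta\to\infty$, we have $\Psi e^{\theta\sigma_3}=\bigO(1)$ in the
interior case and $\zeta^{\sigma_3/4}\Psi e^{\theta\sigma_3}=\bigO(1)$ in the
endpoint case.
\end{itemize}

This is the RH problem for the real pole-free solutions of the Painlev\'e II,
respectively Painlev\'e I, hierarchy, written with closed lenses. It is solvable,
see Section \ref{sec:model}. By Liouville's theorem the solution is unique up to a
constant left factor in $SL_2(\C)$. Therefore
\begin{equation}\label{Ktheta}
 K_\theta(u,v)=-\frac{\Psi_{11}(u)\Psi_{21}(v)-\Psi_{11}(v)\Psi_{21}(u)}{2\pi i(u-v)}
\end{equation}
depends only on $\theta$. For $\theta=i(\frac43\zeta^3+s\zeta)$ it is the
Hastings--McLeod kernel $K^{crit,0}(u,v;s)$ of \cite{CKV}, and for $\kappa=5/2$ it
is the kernel of \cite{CV} up to an affine change of variables.

\subsection{Universality}

Let $x_0$ be as in Theorem \ref{thm:class}(b), with
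$\rho(x)\sim c|x-x_0|^\kappa$ and $\kappa\ge2$. An endpoint is assumed to be a
right endpoint, as we may replace $(A,B)$ by $(-A,-B)$. We call such a point a
\emph{two-sheeted critical point}. Put
\[
 \eps_N=N^{-1/(\kappa+1)}.
\]
For $x$ near $x_0$, let $y_{1,N},y_{2,N}$ be the two roots of $E_N(x,\cdot)$ near
$y_0$, and let $y_1,y_2$ be those of $E$. The function
\[
 \Delta_N=\tfrac14(y_{1,N}-y_{2,N})^2
\]
is analytic and converges to $\Delta=\frac14(y_1-y_2)^2$. In the upper half-plane
we take $\sqrt\Delta=Y-\frac12(y_1+y_2)$, which equals $i\pi\rho$ on $S_1$.

Given real $x_N\to x_0$, expand the branch of $\sqrt{\Delta_N}$ close to
$\sqrt\Delta$ on a small fixed circle about $x_N$, and keep the integrable terms:
\begin{equation}\label{Theta}
 \sqrt{\Delta_N(x)}=\sum_{e\in\kappa+\mathbb Z}a_{e,N}(x-x_N)^e,\qquad
 \Theta_N(x)=\sum_{e>-1}\frac{a_{e,N}}{e+1}(x-x_N)^{e+1}.
\end{equation}
The function $\Theta_N$ takes over the role of the signed equilibrium measure of
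\cite{CK,CKV}. The finitely many $a_{e,N}$ with $-1<e<\kappa$ measure the distance
from criticality.

\begin{theorem}\label{thm:univ}
Let $x_0$ be a two-sheeted critical point. Suppose that $N\eps_N^{e+1}a_{e,N}$
converges for each $e$ with $-1<e<\kappa$, so that
\begin{equation}\label{scaling}
 N\Theta_N(x_N+\eps_N\zeta)\to\theta(\zeta)
\end{equation}
for a phase $\theta$ of order $\kappa$. Then, uniformly for $u,v$ in compact
subsets of $\R$,
\begin{equation}\label{limit}
 \eps_N\,\frac{\Gamma_N(x_N+\eps_Nu)}{\Gamma_N(x_N+\eps_Nv)}\,
 K_{n,N}(x_N+\eps_Nu,x_N+\eps_Nv)\to K_\theta(u,v).
\end{equation}
Here $\Gamma_N(x)=\exp\bigl(-NV_N(x)+\frac N2\int_{x_0}^x(y_{1,N}+y_{2,N})\bigr)$
is a conjugation, which does not affect correlation functions.
\end{theorem}

\begin{remark}
The supports may have any number of components and any other singular points. We
do not treat the local statistics at points where three or more sheets meet, such
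as the one in \cite{DG}.
\end{remark}

\subsection{Double scaling limits}

We give two results in which the hypotheses concern only limiting objects. The
first says that whenever a gap closes at a two-sheeted quadratic zero, the model
passes through the whole family of Hastings--McLeod kernels.

\begin{theorem}\label{thm:merge}
Let $(V_\lambda,W_\lambda)$ be a continuous family of potentials of fixed degrees.
Suppose that for $\lambda=0$ the point $x_0$ is a two-sheeted critical point with
$\rho(x)\sim c(x-x_0)^2$. Suppose that for small $\lambda>0$ the density is
positive in a fixed neighborhood of $x_0$, and that for $\lambda<0$ the support has
a gap which shrinks to $x_0$ as $\lambda\uparrow0$. Then for every $s\in\R$ there
are $\lambda_N\to0$ and $x_N\to x_0$ such that \eqref{limit} holds for $n=N$ and
the potentials $(V_{\lambda_N},W_{\lambda_N})$, with
$\theta=i(\frac{\pi c}3\zeta^3+s\zeta)$.
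\end{theorem}

The second result identifies the parameter explicitly when $\Sigma$ has genus
zero. The normalization of $\Sigma$ has two points at infinity. Let $\Omega$ be the
differential that has simple poles at these points and no other poles, with
$\Omega\sim-dx/x$ on the graph of $Y$. Let $\nu=1$ at an interior point and
$\nu=\frac12$ at an endpoint, and put
\[
 w=\frac1\pi\lim_{x\to x_0,\ x\in S_1}|x-x_0|^{1-\nu}\,
 \Im\frac{\Omega}{dx}(x,Y_+(x)).
\]

\begin{theorem}\label{thm:explicit}
Let $V_N=V$, $W_N=W$, and let $x_0$ be a two-sheeted critical point. Assume that
$\Sigma$ has genus zero and no singular point in $\R^2$ other than $(x_0,y_0)$. If
$\eps_N^\nu(n-N)\to L\in\R$, then \eqref{limit} holds with $x_N=x_0$ and
\[
 \theta(\zeta)=i\pi\Bigl(\frac{c\,\zeta^{\kappa+1}}{\kappa+1}+Lw\zeta\Bigr)
 \qquad\text{or}\qquad
 \theta(\zeta)=\pi\Bigl(\frac{c\,\zeta^{\kappa+1}}{\kappa+1}-2Lw\zeta^{1/2}\Bigr)
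\]
in the interior and the endpoint case, respectively.
\end{theorem}

\begin{remark}
For $\kappa=2$ the scaling is $n^{2/3}(n/N-1)\to L$. After a dilation by
$(\pi\rho''(x_0)/8)^{1/3}$ the limit is $K^{crit,0}$ with
$s=2\pi^{2/3}L\,\rho''(x_0)^{-1/3}w$. This is the formula of
\cite[Theorem 1.2]{CKV}, with $w$ in place of the equilibrium density of the
support.
\end{remark}

\subsection{Outline of the rest of the paper}

In Section 2 we prove Proposition \ref{prop:curve} and show that the differential
system for the biorthogonal polynomials has bounded coefficients. In Section 3 we
split off the block of this system that belongs to a zero of the density. In
Section 4 we construct a part of $\Sigma$ that meets each real line of negative
slope at most once, and we obtain Theorem \ref{thm:class} by adding up angles.
Section 5 contains the proof of Theorem \ref{thm:univ}, and Section 6 the proofs of
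Theorems \ref{thm:merge} and \ref{thm:explicit}.

We write $\hbar=1/N$ and $d=\deg W'$, and $|\cdot|$ denotes the Euclidean or
operator norm. In estimates, $c$ and $C$ are positive constants independent of $N$.
Every statement about $A$ has a counterpart for $B$, and $n$ may be replaced by
$n+\bigO(1)$ in Section 2.

\section{Differential system and the proof of Proposition \ref{prop:curve}}

\subsection{A priori estimates}

Let $J_{jk}=\langle xp_j,q_k\rangle/h_k$, so that $xp_j=\sum_kJ_{jk}p_k$.
Integration by parts in $y$ gives
\begin{equation}\label{J}
 J_{jk}=\langle p_j,W_N'q_k-\hbar q_k'\rangle/h_k,\qquad xQ_k=\sum_jJ_{jk}Q_j.
\end{equation}
Thus $J_{jk}=0$ unless $j-d\le k\le j+1$, and $J_{j,j+1}=1$. We say that a matrix
is bounded near $n$ if its entries within any fixed distance of $(n,n)$ are
$\bigO(1)$.

\begin{lemma}\label{lem:apriori}
There is $R_0>0$ such that the following hold for large $N$.
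\begin{itemize}
\item[\rm(a)] $\mathbb P(\max(|A|,|B|)>t)\le e^{-cNt^2}$ for $t\ge R_0$.
\item[\rm(b)] The zeros of $p_n$ lie in $[-R_0,R_0]$, and $p_{n-1}/p_n$ is the
Stieltjes transform of a probability measure.
\item[\rm(c)] $J$ is bounded near $n$. For every polynomial $P$,
\[
 \Var\Tr P(A)=\bigO(1),\qquad \EE\Tr P(A)=\sum_{p_n(x)=0}P(x)+\bigO(1).
\]
\item[\rm(d)] For bounded continuous $f$ and $\delta>0$,
\[
 N^{-1}\log\mathbb P\Bigl(\Bigl|N^{-1}\Tr f(A)-\int f\,d\mu_1\Bigr|>\delta\Bigr)
 \to-\infty.
\]
\end{itemize}
\end{lemma}

\begin{proof}
We prove (a)--(c) uniformly for all potentials $V_N+f$ with $f$ continuous and
$|f|\le1$. The relations \eqref{J} remain valid for these.

(a) After a scaling $(A,B)\mapsto(\lambda A,B/\lambda)$ we may assume that both
potentials are at least $3x^2-C$. The joint density of the eigenvalues $a_i,b_i$
is proportional to
\[
 \prod_{i<j}(a_i-a_j)^2(b_i-b_j)^2\;e^{-N\sum(V_N(a_i)+W_N(b_i))}
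 \int_{U(n)}e^{N\Tr(aUbU^*)}dU.
\]
Suppose that $|a_1|=t\ge1$ is the largest of all the moduli. Moving $a_1$ to
$s\in[0,1]$ changes the logarithm of the last integral by at most $2Nt^2$, and
$\int_0^1\prod_{j\ge2}(s-a_j)^2ds\ge c^n$. So the conditional density of $a_1$ at
such a point is at most $C^N(2t)^{2n}e^{-Nt^2}$, which gives (a).

(b) We argue as in \cite{EMc,DGK}. Let $P\neq0$ be a real linear combination of
$p_n$ and $p_{n-1}$. By biorthogonality $\int P(x)e^{-N(V_N(x)-xy)}dx$ changes sign
at least $n-1$ times. Since $e^{Nxy}$ is totally positive, so does $P$. Hence $P$
has only real zeros. It follows that $p_{n-1}/p_n$ takes no real value off the real
line, which is the second assertion. Moreover $p_n(x)=\EE\det(x-A)$, so that by (a)
\[
 p_n(x)\ge\tfrac12(x/2)^n-\EE\bigl[(2|A|)^n;\,|A|>x\bigr]>0
\]
when $x$ exceeds a large constant. Negative $x$ are treated in the same way.

(c) By (b), each Laurent coefficient at infinity of $p_k/p_j$ is bounded for
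$j,k=n+\bigO(1)$. Expanding $x=\sum_kJ_{jk}p_k/p_j$ gives a unit triangular system
for the $J_{jk}$, which are therefore bounded. As in \cite{BD,H}, both
\[
 \Var\Tr P(A)=\sum_{j<n\le k}P(J)_{j,k}P(J)_{k,j}
\]
and the difference between $\EE\Tr P(A)=\sum_{j<n}P(J)_{jj}$ and $\Tr P(J^{(n)})$
involve only entries of $J$ near $(n,n)$. Here $J^{(n)}$ is the upper left
$n\times n$ corner of $J$, whose characteristic polynomial is $p_n$.

(d) By uniform approximation we may assume that $f$ agrees with a polynomial on
$[-R_0,R_0]$. By (a) and (c), $\Var\Tr f(A)\le C$ for all the potentials
$V_N+\lambda f$ with $|\lambda|\sup|f|\le1$. Integrating twice in $\lambda$ gives
\[
 \log\EE\,e^{-\lambda N(\Tr f(A)-\EE\Tr f(A))}\le C\lambda^2N^2.
\]
For $n=N$ and fixed potentials, the mean of $N^{-1}\Tr f(A)$ tends to
$\int f\,d\mu_1$, so the probability in (d) is at most $e^{-cN^2}$. In general we
replace $A$ by $(N/n)A$ to reduce to $n=N$. On $\{|A|,|B|\le t\}$ the density of
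\eqref{model} is then within a factor $e^{o(N^2)}$ of the density for $V,W$. We
conclude with (a), since $t$ is arbitrary.
\end{proof}

\subsection{Loop equations}

Take first $n=N$ and fixed potentials. For a monomial $P$ in $A$ and $B$, consider
the equations
\begin{equation}\label{SD}
\begin{aligned}
 \sum_{P=P_1AP_2}\tau(P_1)\tau(P_2)&=\tau\bigl(P(V'(A)-B)\bigr),\\
 \sum_{P=P_1BP_2}\tau(P_1)\tau(P_2)&=\tau\bigl(P(W'(B)-A)\bigr).
\end{aligned}
\end{equation}
Let $F$ be the difference of the two sides of one of them for $\tau=N^{-1}\Tr$.
Integration by parts gives $\EE F=0$. With the extra factor $\bar F$, it shows that
$\EE|F|^2$ is $N^{-2}$ times the mean of a polynomial in normalized traces. So we
can choose matrices of bounded norm along which every $F$ tends to zero and the
spectral measures tend to $\mu_1,\mu_2$, cf.\ \cite{GM}. In the limit we obtain a
tracial state $\tau$ on a $C^*$-algebra with self-adjoint generators $A,B$, whose
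distributions are $\mu_1,\mu_2$, such that \eqref{SD} holds. By series expansion
and analytic continuation, $P$ may contain resolvents.

\begin{proof}[Proof of Proposition \ref{prop:curve}]
We follow the computation of \cite{E}. Put
\[
 R_1=(x-A)^{-1},\quad R_2=(y-B)^{-1},\quad H=\tau(R_1R_2),\quad
 U=\tau\bigl((V'(x)-V'(A))R_1R_2\bigr).
\]
Define $E$ by \eqref{EN}, with $V,W,1,\tau$ in place of
$V_N,W_N,n/N,N^{-1}\EE\Tr$. The first equation in \eqref{SD}, with $P=R_1R_2$ and
with $P=R_2$, gives
\[
 (y-Y)(1-H)=y-V'+U,\qquad \tau(V'(A)R_2)=yG_2-1.
\]
The second one, with $P=(V'(x)-V'(A))R_1R_2$, then gives $(x-X)(y-V'+U)=E$. Hence
\begin{equation}\label{factor}
 E(x,y)=(x-X(y))\,(y-Y(x))\,(1-H(x,y)),\qquad x\notin S_1,\ y\notin S_2,
\end{equation}
and $E$ vanishes on both graphs.

By the Newton polygon, as $x\to\infty$ the roots of $E(x,\cdot)$ are $Y(x)$ and $d$
roots of size $|x|^{1/d}$, and the latter are permuted cyclically. If $E$ were
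reducible, $Y$ would be the root of a factor that is monic and linear in $y$. But
$Y$ is not a polynomial. So $E$ is irreducible and has two branches at infinity.

Now return to the general model \eqref{model}. In every product of traces used
above, one factor involves only one of the matrices. By Lemma
\ref{lem:apriori}(c) and the Cauchy--Schwarz inequality, the same computation holds
for $N^{-1}\EE\Tr$, as an identity of formal series in $1/x$ and $1/y$, with an
error $\bigO(\hbar)$ in each coefficient. We substitute for $y$ the series of
\begin{equation}\label{YN}
 Y_N=V_N'-\hbar p_n'/p_n
\end{equation}
and use Lemma \ref{lem:apriori}(c) again. This shows that
\begin{equation}\label{ENYN}
 \text{each Laurent coefficient of } E_N(x,Y_N(x)) \text{ at infinity is }
 \bigO(\hbar).
\end{equation}
The $E_N$ are bounded and $Y_N\to Y$. So every limit point of $E_N$ vanishes on the
graph of $Y$. It has the same leading term in $y$ as $E$, and thus equals $E$.
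\end{proof}

\subsection{The differential system}

The algebraic part of the next proposition goes back to Bertola, Eynard and Harnad
\cite{BEH}. We need it together with bounds. Let
\[
 \mathbf p=(p_{n-d},\dots,p_n)^T,\qquad u_1(x)=\int\log|x-s|\,d\mu_1(s).
\]
The function $u_1$ is continuous on $\C$, because $\rho$ is bounded.

\begin{proposition}\label{prop:ode}
For large $N$ there are a real polynomial matrix $D$, of bounded degree and with
bounded coefficients, and entire row vectors $\mathbf r_\pm$ with
$\mathbf r_-(\bar x)=\overline{\mathbf r_+(x)}$, such that
\begin{gather}
 \hbar\mathbf p'=D\mathbf p,\qquad \hbar\mathbf r_\pm'=-\mathbf r_\pm D,\qquad
 \mathbf r_\pm\mathbf p=1,\label{ode}\\
 K_{n,N}(x,x')=-\frac{(\mathbf r_+-\mathbf r_-)(x')\,\mathbf p(x)}{2\pi i(x-x')}.
 \label{CD}
\end{gather}
Uniformly on bounded sets,
\begin{equation}\label{growth}
 |\mathbf p(x)|\le e^{Nu_1(x)+o(N)},\qquad
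 |\mathbf r_\pm(x)|\le e^{-Nu_1(x)+o(N)}\quad\text{for }\pm\Im x\ge0.
\end{equation}
Finally, if $l_N$ is the leading coefficient of $W_N'$, then coefficientwise
\begin{equation}\label{char}
 -l_N\det\bigl(y-V_N'(x)+D(x)\bigr)=E_N(x,y)+\bigO(\hbar).
\end{equation}
\end{proposition}

\begin{proof}
Let $L_{jk}=\langle p_j,yq_k\rangle/h_k$. Then $L_{jk}=0$ for $k<j-1$, and
$L_{j,j-1}=\gamma_j:=h_j/h_{j-1}$. Integration by parts in $x$ and differentiation
of \eqref{kernel} give
\begin{equation}\label{L}
 \hbar p_j'=V_N'p_j-\sum_kL_{jk}p_k,\qquad
 \hbar Q_k'=-V_N'Q_k+\sum_jL_{jk}Q_j.
\end{equation}
Hence $L_{jk}=V_N'(J)_{jk}$ for $k\ge j$, and
\begin{equation}\label{string}
 \gamma_j=V_N'(J)_{j,j-1}-\hbar j.
\end{equation}
So $L$ is banded and bounded near $n$.

By \eqref{J}, $J_{ik}=W_N'(L)_{ik}$ for $k\le i$. If $k<j\le i$, every product of
entries of $L$ that contributes to it contains the factor $\gamma_j$. For $j$ near
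$n$ these entries of $J$ are therefore $\bigO(\gamma_j)$, and then so is
$V_N'(J)_{j,j-1}$. Now \eqref{string} gives $\gamma_j\ge c$, whence
\[
 J_{j,j-d}=l_N\gamma_j\cdots\gamma_{j-d+1}\ge c.
\]
We can thus solve the recurrence in both directions. Each $p_j$ with
$j=n+\bigO(1)$ is a combination of the entries of $\mathbf p$ whose coefficients
are polynomials of bounded degree and size. With \eqref{L} this gives $D$.

We also note that for fixed $m$ and large $n$ the polynomials $x^ip_j$, with
$0\le i\le m$ and $n-d\le j\le n$, are linearly independent. Indeed, by induction
on $m$ their span contains the $(d+1)(m+1)$ polynomials $p_k$ with
$n-d-dm\le k\le n+m$.

From \eqref{J} we get
\[
 (x-s)K_{n,N}(x,s)=\sum_{j,k}(1_{j<n}-1_{k<n})J_{jk}Q_j(s)p_k(x)
 =:\mathbf Q(s)\mathbf p(x),
\]
where the entries of the row vector $\mathbf Q$ are bounded linear combinations of
$Q_{n-1},\dots,Q_{n+d-1}$. In the same way \eqref{L} gives
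$\hbar(\partial_x+\partial_s)K_{n,N}=\mathbf F(x,s)\mathbf p(x)$, with $\mathbf F$
a polynomial in $x$ of bounded degree. By the linear independence,
\[
 \hbar\mathbf Q'(s)+\mathbf Q(s)D(x)=(x-s)\mathbf F(x,s),
\]
and so $\hbar\mathbf Q'=-\mathbf QD$. Put
\[
 \mathbf r_\pm(x)=\int\frac{\mathbf Q(s)}{x-s}\,ds,\qquad\pm\Im x>0.
\]
Since $\mathbf Q$ is orthogonal to polynomials of degree less than $n-1$, the
vectors $\mathbf r_\pm$ satisfy the same equation as $\mathbf Q$, and hence extend
to entire functions. We have $\mathbf r_\pm\mathbf p=\int K_{n,N}(x,s)ds=1$ and
$\mathbf r_+-\mathbf r_-=-2\pi i\mathbf Q$. This proves \eqref{ode} and \eqref{CD}.

The bound on $\mathbf p$ holds because the zeros of its entries are bounded and
have the limiting distribution $\mu_1$. For $\mathbf r_\pm$ we use the identity
\[
 \int\frac{Q_{n-1}(s)}{x-s}\,ds=\EE\det(x-A)^{-1}.
\]
It follows from Andr\'eief's formula, since dividing the Vandermonde determinant by
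$\prod(x-a_i)$ replaces its row $(a_i^{n-1})$ by $((x-a_i)^{-1})$. As
$|\det(x-A)|^{-1}\le|\Im x|^{-n}$, Lemma \ref{lem:apriori}(d) gives the bound at
each non-real point. By \eqref{ode}, $N^{-1}\log|\mathbf r_\pm|$ is uniformly
Lipschitz on bounded sets, so the bound is uniform up to the real line.

The vector $\mathbf v=\mathbf p/p_n$ is analytic and locally bounded outside
$[-R_0,R_0]$, and its last entry is $1$. It satisfies
$(D-\hbar p_n'/p_n)\mathbf v=\hbar\mathbf v'$. Therefore
\begin{equation}\label{charYN}
 \det(Y_N-V_N'+D)=\bigO(\hbar)\quad\text{locally uniformly outside }[-R_0,R_0].
\end{equation}
Let $e_N=E_N+l_N\det(y-V_N'+D)$. It has degree at most $d$ in $y$ and bounded
degree in $x$. By \eqref{ENYN} and \eqref{charYN}, the Laurent coefficients of
$e_N(x,Y_N(x))$ are $\bigO(\hbar)$. If $|e_N|/\hbar$ were unbounded, a limit point
of $e_N/|e_N|$ would vanish on the graph of $Y$. This is impossible, because $E$ is
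irreducible of degree $d+1$ in $y$.
\end{proof}

\section{Local reduction near a zero of the density}

From now on $x_0\in S_1$ is a zero of $\rho$. Adding multiples of the identity to
$A$ and $B$ gives a model of the same form, with a translated curve. So we assume
that $x_0=y_0=0$, and in Theorem \ref{thm:univ} also that $x_N=0$. All assertions
may be proved along subsequences, and we pass to subsequences without comment. An
analytic function is called real if it is real on the real line.

\subsection{Block diagonalization}

The following is a version of Sibuya's splitting theorem, cf.\ \cite{W}.

\begin{lemma}\label{lem:block}
Let $\cA_N$ be analytic matrix functions that converge to $\cA$ near a point $x_*$,
and partition the spectrum of $\cA(x_*)$ into disjoint sets. On a fixed disk about
$x_*$ there are analytic $T_N$, uniformly bounded together with their inverses,
such that $T_N^{-1}\cA_NT_N+\hbar T_N^{-1}T_N'$ is block diagonal, with one block
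for each set. The characteristic polynomials of the blocks differ by $\bigO(\hbar)$
from the corresponding factors of that of $\cA_N$. If $x_*$ and $\cA_N$ are real
and the sets are invariant under conjugation, then $T_N$ can be taken real.
\end{lemma}

\begin{proof}
It suffices to treat two sets and
$\cA(x_*)=\operatorname{diag}(\Lambda_1,\Lambda_2)$. We look for
$T_N=\left(\begin{smallmatrix}I&\tilde Z\\Z&I\end{smallmatrix}\right)$. In terms of
the blocks of $\cA_N$, the condition on $Z$ is
\[
 \hbar Z'=Z\cA_{11}-\cA_{22}Z-\cA_{21}+Z\cA_{12}Z,
\]
and the one on $\tilde Z$ is similar. The operator
$\mathcal SZ=Z\Lambda_1-\Lambda_2Z$ is invertible. Take a rhombus centered at $x_*$,
with a horizontal diagonal, such that $\Re\lambda x$ is not constant on any side
for any eigenvalue $\lambda$ of $\mathcal S$. Integration from the vertex where
$\Re\lambda x$ is largest gives a right inverse of $\hbar\partial-\lambda$ on
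bounded analytic functions. Its norm is bounded independently of $\hbar$ and of
the size of the rhombus. By triangularization, $\hbar\partial-\mathcal S$ has such
a right inverse too, and in the real case we average it with its conjugate. On a
small rhombus the contraction principle now gives small solutions $Z,\tilde Z$. On
a smaller disk $\hbar T_N'=\bigO(\hbar)$, which gives the remaining assertion.
\end{proof}

\subsection{The critical block}

Let $m$ be the multiplicity of $0$ as a root of $E(0,\cdot)$, and put
\[
 \phi(x)=\Re\int_0^xY=\Re V(x)-u_1(x)-V(0)+u_1(0).
\]
The Laplacian of $\phi$ is $-2\pi\mu_1$, and $\phi(x)=o(|x|)$ as $x\to0$.

\begin{proposition}\label{prop:block}
On a fixed disk about $0$ there are a real, uniformly bounded, analytic $m\times m$
matrix $\cB_N$, a real analytic column $\psi$, and analytic rows $r_\pm$ with
$r_-(\bar x)=\overline{r_+(x)}$, which have the following properties.
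\begin{itemize}
\item[\rm(a)] The characteristic polynomial of $\cB_N(x)$ is within $\bigO(\hbar)$
of the monic factor of $E_N(x,\cdot)$ formed by its $m$ roots near $0$.
\item[\rm(b)] $\hbar\psi'=-\cB_N\psi$, $\ \hbar r_\pm'=r_\pm\cB_N$, and
$r_\pm\psi=1$.
\item[\rm(c)] $|\psi|\le e^{-N\phi+o(N)}$, and $|r_\pm|\le e^{N\phi+o(N)}$ for
$\pm\Im x\ge0$.
\item[\rm(d)] For real $x,x'$,
\[
 e^{N(V_N(x')-V_N(x))}K_{n,N}(x,x')
 =-\frac{(r_+-r_-)(x')\psi(x)}{2\pi i(x-x')}+\bigO(e^{-cN}).
\]
\item[\rm(e)] $|r_+(0)-r_-(0)|\ge e^{-o(N)}$.
\end{itemize}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:block} to $\cA_N=V_N'-D$ at $0$, separating the eigenvalue $0$
from the others. With $c_N=e^{N(V(0)-u_1(0))}$, split
\[
 c_Ne^{-NV_N}T_N^{-1}\mathbf p=\binom{\psi}{\tilde\psi},\qquad
 c_N^{-1}e^{NV_N}\mathbf r_\pm T_N=(r_\pm,\tilde r_\pm).
\]
Proposition \ref{prop:ode} gives (a), the differential equations, and the bounds
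(c) for both blocks.

The second block of the system has a bounded inverse, so
$|\tilde\psi|\le C\hbar|\tilde\psi'|$. By Cauchy's estimate, the maximum of
$|\tilde\psi|$ over a disk is at least halved when the radius decreases by
$2C\hbar$. Hence
\[
 \max_{|x|\le r/2}|\tilde\psi|\le2e^{-crN}\max_{|x|\le r}|\tilde\psi|,
\]
with $c$ independent of $r$. Since $\phi=o(|x|)$, we can fix $r$ so small that
$\tilde r_\pm(x')\tilde\psi(x)$ is exponentially small for complex $x$ and real
$x'$ of modulus at most $r/2$. The pairings $r_\pm\psi$ are therefore constants of
the form $1+\bigO(e^{-cN})$, and we divide $r_\pm$ by them. On a smaller disk the
numerator in (d) now differs from the exact one by an exponentially small function.
This function is analytic in $x$ and vanishes at $x=x'$, so (d) follows.

Suppose that (e) fails. By Gronwall's inequality, $r_+-r_-$ is exponentially small
on a fixed disk along a subsequence. On a smaller disk the bound (c) for $r_+$ then
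holds in both half-planes, while $|r_+|\ge1/|\psi|\ge e^{N\phi-o(N)}$. Thus $\phi$
is the uniform limit of the subharmonic functions $N^{-1}\log|r_+|$. This
contradicts $0\in S_1$.
\end{proof}

\subsection{An inequality at endpoints}

The next lemma replaces the Euler--Lagrange inequality of the one-matrix model.

\begin{lemma}\label{lem:edge}
If $0$ is a right endpoint of $S_1$, then $E(x,\cdot)$ has a root
$\tilde y(x)\ne Y(x)$ which tends to $0$ as $x\downarrow0$ and satisfies
$\Re\tilde y(x)\le Y(x)$ for small $x>0$.
\end{lemma}

\begin{proof}
Suppose not. By the Puiseux expansions there is an interval $(0,x_2]$ on which the
$m$ roots are distinct and $\delta=\min_{\tilde y\ne Y}\Re\tilde y-Y$ is positive.
Near any $x_*\in(0,x_2]$, diagonalize the system by Lemma \ref{lem:block}. The
component of $\psi$ that belongs to $\tilde y\neq Y$ is a multiple of
$\exp(-N\int\tilde y+o(N))$. It satisfies Proposition \ref{prop:block}(c) in a full
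neighborhood of $x_*$, and $\Re\int(\tilde y-Y)$ has no local minimum. So this
component is $\bigO(e^{-N\phi-cN})$ close to $x_*$. Since
$|\psi|\ge1/|r_+|\ge e^{-N\phi-o(N)}$ on the real line, the component that belongs
to $Y$ dominates exponentially.

The row $r=r_+-r_-$ satisfies $r\psi=0$. Hence its component that belongs to $Y$ is
exponentially small relative to $|r|$. Covering $[x_1,x_2]$ by finitely many
neighborhoods, we get for $0<x_1<x_2$
\[
 |r(x_2)|e^{-N\phi(x_2)}\ge|r(x_1)|e^{-N\phi(x_1)}
 \exp\Bigl(N\int_{x_1}^{x_2}\delta-o(N)\Bigr).
\]
The left side is at most $e^{o(N)}$. By Proposition \ref{prop:block}(e) and
Gronwall's inequality, $|r(x_1)|e^{-N\phi(x_1)}\ge e^{-CNx_1-o(N)}$. For small
$x_1$ this is a contradiction.
\end{proof}

\section{Geometry of the spectral curve and the proof of Theorem \ref{thm:class}}

\subsection{The liquid region}

The set $\cL$ below corresponds to the region filled by the flow from $\mu_1$ to
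$\mu_2$ that was introduced by Matytsin \cite{M} and studied by Guionnet \cite{G}.
We construct it directly from \eqref{SD}. Write $\rho_2$ for the density of
$\mu_2$.

\begin{proposition}\label{prop:liquid}
There is a subset $\cL$ of $\Sigma\cap\{\Im x<0<\Im y\}$ with the following
properties.
\begin{itemize}
\item[\rm(a)] After the singular points of $\Sigma$ are removed, $\cL$ is a union
of components of $\Sigma\cap\{\Im x<0<\Im y\}$.
\item[\rm(b)] Each line $x+ty=z$ with $t>0$ and $z\in\R$ contains at most one point
of $\cL$.
\item[\rm(c)] With finitely many exceptions, the points of the closure of $\cL$
with $x\in\R$, $y\notin\R$ are exactly the points $(x,Y_+(x))$ with $\rho(x)>0$,
and those with $y\in\R$, $x\notin\R$ are exactly the points $(X_-(y),y)$ with
$\rho_2(y)>0$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: Construction.} For $t>0$ and $\Im\omega<0$, let
$R=(\omega-A-tB)^{-1}$ and $g=g(\omega)=\tau(R)$. Suppose that
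\begin{equation}\label{surface}
 t\,\tau(RR^*)=1,
\end{equation}
or equivalently that $z=\omega+tg$ is real. The numbers $a=t\tau(ARR^*)$ and
$b=t\tau(BRR^*)$ are real. Define
\begin{equation}\label{xy}
 x=\omega-tb,\qquad y=b+g=(\bar\omega-a)/t,
\end{equation}
and let $\cL$ be the set of all these points. They satisfy $x+ty=z$ and
$\Im x<0<\Im y$. By \eqref{factor} they lie on $\Sigma$ once we show that
$H(x,y)=1$.

The second equation in \eqref{SD}, applied to $BP-PB$, gives
\begin{equation}\label{lib}
 \sum_{P=P_1BP_2}\bigl[\tau(P_1)\tau(BP_2)-\tau(P_1B)\tau(P_2)\bigr]
 =\tau(P[A,B]).
\end{equation}
Take $P=RTR^*$ with $T=R_2F$, where $F$ is a function of $A$. Since
$R-R^*=(\bar\omega-\omega)RR^*$, the factors $R$ and $R^*$ contribute to the left
side
\[
 t(g-\bar g)\,\tau(TR^*BR)-b\,\tau(T(R-R^*)).
\]
The sum over the letters $B$ within $R_2$ telescopes to
\[
 g\,\tau(R_2FR^*)-\tau(RR_2)\,\tau(FR^*).
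\]
Since $[A,B]=[A+tB,B]$, the right side of \eqref{lib} equals
\[
 (\bar\omega-\omega)\,\tau(TR^*BR)-\tau(TBR)+\tau(BTR^*).
\]
The terms with $\tau(TR^*BR)$ cancel by \eqref{surface}. For $y$ as in \eqref{xy}
we have $(B-b)R_2=gR_2-1$, and what remains is
\begin{equation}\label{key}
 \tau\bigl(R_2F(B-b)R\bigr)=\bigl(\tau(RR_2)-1\bigr)\,\tau(FR^*).
\end{equation}
For $F=1$ this reads $(g-\bar g)(\tau(RR_2)-1)=0$, so $\tau(RR_2)=1$. For $F=R_1$
we use $t(B-b)R=(x-A)R-1$ and obtain $\tau(R_2R)-H=0$. Hence $H=1$.

\emph{Step 2: Proof of (a) and (b).} We use the following result of Biane
\cite{B}, for the distribution of $A+tB$. The map $\omega\mapsto\omega+tg(\omega)$
takes $\{\Im\omega<0,\ t\tau(RR^*)<1\}$ conformally onto the lower half-plane and
extends to a homeomorphism of the closures. Call its inverse $\omega(z)$. The
solutions of \eqref{surface} are the non-real values of $\omega(z)$ for real $z$.
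This gives (b).

Equation \eqref{surface} defines a smooth surface in $(\omega,t)$-space, since
$\tau(RR^*)$ has nonzero derivative in $\Im\omega$. The map \eqref{xy} from this
surface to $\Sigma\cap\{\Im x<0<\Im y\}$ is continuous. It is injective and proper,
because $t=-\Im x/\Im y$, $\omega=\omega(x+ty)$, $\Im\omega=\Im x$ and $|b|\le|B|$.
Invariance of domain gives (a).

\emph{Step 3: Proof of (c).} By \eqref{xy}, exchanging $A$ and $B$ and replacing
$(\omega,t)$ by $(\bar\omega/t,1/t)$ exchanges $x$ and $y$. So it suffices to study
$t\to0$. Let $y(z,t)$ be the second coordinate of the point of $\cL$ on the line
$x+ty=z$, and put $y(z,t)=0$ if there is none. From \eqref{surface} we see that
$\omega$, $z$ and $x$ stay bounded on $\cL$ as $t\to0$. Then so does $y$, since
$E(x,y)=0$.

Let $\beta(\omega)=\tau(BR)$. The functions $g(\omega(z))$ and
$(2\beta+g^2)(\omega(z))$ are bounded and analytic in the lower half-plane and
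vanish at infinity. Their imaginary parts on $\R$ are $\Im y(z,t)$ and
$\Im(y(z,t)^2)$. Indeed, $\Im\beta=b\Im g$ under \eqref{surface}, and
$|\Im\beta|\le|B|\Im g$ always. As $t\to0$ the two functions converge to $G_1$ and
$2\tau(BR_1)+G_1^2$. By \eqref{SD} with $P=R_1$, these limits differ from $-Y$ and
$-Y^2$ by real polynomials. Hence, weakly in $z$,
\begin{equation}\label{weak}
 \Im y(z,t)\to\Im Y_+(z),\qquad\Im(y(z,t)^2)\to\Im(Y_+(z)^2).
\end{equation}

Let $z_0\in\R$ be such that $E(z_0,\cdot)$ has simple roots. For $(z,t)$ near
$(z_0,0)$, the bounded solutions of $E(z-ty,y)=0$ are distinct analytic functions
of $(z,t)$, each of them real throughout or non-real throughout. By (a) and (b),
for $t>0$ the function $y(z,t)$ is either identically zero or identically equal to
one non-real solution. By \eqref{weak}, $\rho=0$ near $z_0$ in the first case. In
the second case $\rho>0$ and $y(z,0+)=Y_+(z)$ near $z_0$.
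\end{proof}

\subsection{Sectors at a zero of the density}\label{sec:sectors}

We regard $\cL$ and
\[
 \cX=\{(x,Y(x)):\Im x>0\},\qquad\cY=\{(X(y),y):\Im y<0\}
\]
as subsets of the normalization of $\Sigma$. An arc is called real if both $x$ and
$y$ are real on it. Proposition \ref{prop:liquid}(c) gives the following adjacency
rule: \emph{each boundary arc of $\cX$, $\cY$ or $\cL$ is real, or separates $\cL$
from $\cX$, or separates $\cL$ from $\cY$.}

The three sets are disjoint. For $\cL$ this is clear from the signs of $\Im x$ and
$\Im y$. Next, $\Im y\ge0$ on the boundary of $\cX$ and $\Im x\le0$ on that of
$\cY$. So these two connected sets are disjoint or equal, and they are not equal
because $\Im y>0$ somewhere on the boundary of $\cX$.

Consider the branch from Theorem \ref{thm:class}, with local parameter $\zeta$ in a
small disk. The sets $\Im x=0$ and $\Im y=0$ consist of finitely many analytic arcs
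issuing from $\zeta=0$, any two of which coincide or meet only at $0$. In this disk:
\begin{itemize}
\item $\cX$ is one sector, of opening $\pi/q$;
\item $\cY$ is absent or is one sector, of opening $\pi/p$;
\item $\cL$ is a union of sectors, each of opening at least $0$ and at most
$\pi/\max(p,q)$.
\end{itemize}
Start in $\cX$ and move around $0$ in both directions, using the adjacency rule.
At least one side of $\cX$ is not real, since $0\in S_1$. If we meet no real arc,
the sectors fill the disk in one of the cyclic orders
\[
 (\cX\cL),\qquad(\cX\cL\cY\cL).
\]
If we meet a real arc, then the branch is real, and the sectors fill one of the two
half-disks bounded by its real arcs. Up to reversal, which corresponds to
$(A,B)\mapsto(-A,-B)$, their order is one of
\[
 \cX\cL,\quad\cL\cX\cL,\quad\cX\cL\cY,\quad\cL\cX\cL\cY,\quad\cX\cL\cY\cL,\quad
 \cL\cX\cL\cY\cL.
\]
The point $x_0$ is an endpoint of $S_1$ exactly when such a chain begins with
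$\cX$. For a chain we choose $\zeta$ so that the half-disk is $0<\arg\zeta<\pi$,
$x=\pm\zeta^q$ and $y=\sum_{j\ge p}c_j\zeta^j$ with real $c_j$. On a side of $\cX$
with direction $\vartheta$ we then have
\begin{equation}\label{rhoside}
 \pi\rho(x)=\sum_{j\ge p}c_j|x|^{j/q}\sin j\vartheta.
\end{equation}

One more rule is needed. Suppose that $p=q$ and that some sector of $\cL$ has the
full opening $\pi/q$. Then $y/x\to-\alpha$ with $\alpha>0$, and
\begin{equation}\label{z}
 z:=y+\alpha x=c'\zeta^\ell+\cdots,\qquad c'\ne0,\quad\ell>q.
\end{equation}
The arcs on which $z$ is real have directions spaced by $\pi/\ell$, and the sign of
$z$ alternates between them. By Proposition \ref{prop:liquid}(b),
\begin{equation}\label{rule}
 \cL\text{ contains at most one of these arcs of each sign.}
\end{equation}

\subsection{Proof of Theorem \ref{thm:class}(a)}

We go through the eight configurations.

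\emph{The cycle $(\cX\cL)$.} We have $\Im x<0$ outside $\cX$, so $q=1$. Then $\cL$
has opening $\pi$, so $p=1$. Whenever $q=1$ the density is analytic and
non-negative, and so its exponent is $2k$.

\emph{The cycle $(\cX\cL\cY\cL)$.} Adding the angles gives
$2\le\frac1q+\frac1p+\frac2{\max(p,q)}$. So either $q=1$ and $p\le3$, or $(q,p)$ is
$(2,1)$, $(3,1)$ or $(2,2)$.
\begin{itemize}
\item For $(2,1)$, $y$ is a local parameter and the sides of $\cX$ are
perpendicular. A side that is not tangent to the real $y$-axis gives the exponent
$1/2$. On that axis $\Im x=-\pi\rho_2(y)$ vanishes to some even order $2k$, while
$|dx/dy|\asymp|y|$. So on a tangent side
$\Im y\asymp|y|^{2k-1}\asymp|x|^{k-1/2}$.
\item For $(3,1)$ the inequality is an equality. Both sides of $\cX$ make the angle
$\pi/3$ with the real $y$-axis, and both exponents are $1/3$.
\item For $(2,2)$ all four sectors have opening $\pi/2$, and \eqref{rule} applies.
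If $\ell\ge5$, each sector of $\cL$ contains at least two arcs. If $\ell=4$, the
two opposite sectors of $\cL$ contain arcs of the same sign. Hence $\ell=3$. Since
$\pi\rho=\Im z$ on the sides of $\cX$, one exponent is $3/2$ and the other is $j/2$
with $j\ge3$.
\end{itemize}

\emph{The chain $\cX\cL$.} Here $q=2$ and $\cL$ has opening $\pi/2$, so $p\le2$.
For every chain with $q=2$, \eqref{rhoside} gives an exponent $j/2$ with $j\ge p$
odd.

\emph{The chain $\cL\cX\cL$.} Here $q=3$ and $p\le3$. Moreover $p$ is odd, since
$\Im y>0$ at both ends. For $p=1$ both exponents are $1/3$. For $p=3$, the arcs
with directions $\pi/\ell$ and $\pi-\pi/\ell$ lie in $\cL$. They have the same sign
if $\ell$ is even, and if $\ell\ge7$ the direction $2\pi/\ell$ gives a third arc.
By \eqref{rule}, $\ell=5$, and both exponents are $5/3$.

\emph{The chain $\cL\cX\cL\cY$.} The first sector has opening $\pi/q$, so $p\le q$.
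The signs of $\Im y$ at the two ends show that $p$ is even. The second sector of
$\cL$ gives $0\le1-\frac2q-\frac1p\le\frac1q$. Hence $(q,p)$ is $(4,2)$, $(5,2)$,
$(6,2)$ or $(4,4)$. In the last case $\cL$ consists of the sectors $(0,\pi/4)$ and
$(\pi/2,3\pi/4)$. They contain the following pairs of arcs of equal sign:
\[
 \tfrac\pi5,\ \tfrac{3\pi}5\ \ (\ell=5),\qquad
 \tfrac\pi7,\ \tfrac{5\pi}7\ \ (\ell=7),\qquad
 \tfrac\pi8,\ \tfrac{5\pi}8\ \ (\ell=8).
\]
For $\ell\ge9$ they contain at least three arcs. So $\ell=6$. In all four cases,
\eqref{rhoside} with $\vartheta=\pi/q$ and $\vartheta=2\pi/q$ gives the exponents
in the table.

\emph{The chain $\cX\cL\cY\cL$.} This is the previous case with $A$ and $B$
exchanged. So $q=2$ and $p\in\{4,5,6\}$, or $(q,p)=(4,4)$ and $\ell=6$. In the
latter case the exponent is $3/2$.

\emph{The chain $\cL\cX\cL\cY\cL$.} The first and last sectors give $p\le q$ and
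$q\le p$, and \eqref{z} holds. The directions just beyond $\cX$ satisfy
$\Im x<0<\Im y$, so the middle sector has opening $\pi/q$ as well. Each of the
three sectors of $\cL$ then contains an arc, contrary to \eqref{rule}.

\emph{The chain $\cX\cL\cY$.} We have $0\le1-\frac1q-\frac1p\le\frac1{\max(p,q)}$.
So either $q=2$ and $p\in\{2,3,4\}$, or $(q,p)$ is $(4,2)$, $(3,2)$ or $(3,3)$. By
\eqref{rhoside}, the exponents in the last three cases are $1/2$, $2/3$ and $j/3$
with $j\ge4$, $3\nmid j$. It remains to exclude $\ell=4$ and $\ell=5$ for $(3,3)$.

On the side of $\cL$ with direction $\pi/3$ we have $\Im z>0$, and on the side with
direction $2\pi/3$ we have $\Im z<0$. This excludes $\ell=5$. Suppose that
$\ell=4$, which is the Ising singularity. Then $c'<0$, and $0$ is a right endpoint
of both $S_1$ and $S_2$.

We first show that $m\le4$. Let $\varpi$ be the probability measure on
$S_1\times S_2$ defined by $\int f_1(a)f_2(b)\,d\varpi=\tau(f_1(A)f_2(B))$. Taking
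the jump of $H$ across $S_1$ in \eqref{factor}, we find for $\mu_1$-almost every
$a$
\[
 \int\frac{\varpi(db\,|\,a)}{y-b}=\frac{E(a,y)}{(a-X(y))(y-Y_+(a))(y-Y_-(a))}.
\]
Letting $a\to0$ shows that $-E(0,y)/(y^2X(y))$ is the Stieltjes transform of a
probability measure. So its modulus is at least $c|y|$ for small imaginary $y$.
Since $|X(y)|\asymp|y|$, we get $m\le4$. Our branch accounts for three roots. Thus
at most one other branch passes through the origin, and it has the form
$y=c_1x+\bigO(x^2)$ with real $c_1$.

For small $x>0$ we have $z\asymp-x^{4/3}$ on the graph of $Y$, and $\Re z>0$ at the
two other points of our branch above $x$. By Lemma \ref{lem:edge} the other branch
exists, and $z\le-cx^{4/3}$ on it. This forces $c_1<-\alpha$. Likewise, for small
$y>0$ we have $z<0$ on the graph of $X$, and $\Re z>0$ at the two other points of
our branch above $y$. Lemma \ref{lem:edge} for $B$ gives $z<0$ on the other branch.
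But there $z\sim(1+\alpha/c_1)y>0$. This contradiction completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:class}(b) and (c)}

(b) The function $\Delta$ is real analytic, and
$\sqrt\Delta=Y-\frac12(y_1+y_2)$ has imaginary part $\pi\rho$ on $\R$. If $\Delta$
vanishes to even order, then $\sqrt\Delta$ and $\rho$ are analytic, and the
exponent is $2k$. If it vanishes to odd order $j$, then $0$ is an endpoint, say a
right endpoint. Lemma \ref{lem:edge} gives $\sqrt\Delta\sim Cx^{j/2}$ with $C>0$.
Positivity of $\rho$ for $x<0$ now forces $j\equiv1\pmod4$.

(c) We add a Gaussian matrix of critical variance to a singular one-matrix model,
a mechanism studied in \cite{CKLW}. For $k\in\{1,2\}$ and a polynomial $T>0$ on
$\R$, put
\[
 F(y)=y^{2k}(y-\xi)T(y)\bigl((y+2)y(y-1)(y-2)\bigr)^{1/2}.
\]
Choose $\xi\in(0,1)$ with $\int_0^1F=0$, and scale $T$ so that
$\rho_2=\pi^{-1}\Im F_+$ is a probability density on $[-2,0]\cup[1,2]$. Then
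$F=\frac12U'-G_2$ for a confining polynomial $U$. The signs of $F$ outside the
support give the Euler--Lagrange conditions, so $\rho_2$ is the limiting density
of the one-matrix model with potential $U$. The integral $\int y^{-3}\rho_2$ is
negative if $T$ is concentrated near $-1$ and positive if $T$ is concentrated near
$3/2$. So we can choose $T$ for which it vanishes.

Let $1/a=\int y^{-2}\rho_2$, $V=ax^2/2$ and $W=U+y^2/(2a)$. Then $B$ follows the
one-matrix model with potential $U$, and $aA-B$ is an independent GUE matrix of
variance $a$. By the result of \cite{B} used above, $Y$ is the inverse of
$y\mapsto y/a+G_2(y)$, and $y_0=0$ is one of its boundary values. Near this point,
$x-x_0\sim Cy^{5/2}$ if $k=1$. If $k=2$, then $x-x_0\sim-y^3\int s^{-4}\rho_2$, and
the expansion contains a term $y^{9/2}$. In both cases $y^{1/2}$ is a local
parameter, so $(q,p)=(5,2)$ and $(6,2)$, respectively.\qed

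\section{Proof of Theorem \ref{thm:univ}}

\subsection{Solvability of the model problem}\label{sec:model}

We need that the RH problem for $\Psi$ has a solution $\Psi(\zeta;\theta)$ that is
continuous in the coefficients of $\theta$, with (c) holding locally uniformly in
them.

In the endpoint case this is the result of Claeys \cite[Section 2.1]{C}, after the
lenses around the negative real axis are closed. There $t_{2k+1}$ is fixed and
$t_{2k}=0$. A real affine change of $\zeta$ achieves this, up to a term
$\bigO(\zeta^{-1/2})$ in $\theta$ which does not affect (c).

In the interior case write $\theta=iP$ in the upper half-plane. Take the RH problem
of \cite[Section 2.1]{CKV} with $\alpha=0$, with $P$ in place of
$\frac43\zeta^3+s\zeta$, and with four rays that make the angle $\pi/(4k+2)$ with
the real axis. As in that paper, it corresponds to a Fredholm operator of index
zero, depending analytically on $P$. The proof of the vanishing lemma in
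\cite[Section 2.2]{CKV} uses only three properties of $P$:
\begin{itemize}
\item $P$ is real on $\R$;
\item $e^{2iP}$ is bounded between $\R$ and the two upper rays;
\item $e^{-2iP}$ is bounded on $-1\le\Im\zeta\le0$ and is $\bigO(e^{-c|\zeta|^2})$
on $\Im\zeta=-1$.
\end{itemize}
They hold for every real $P$ of degree $2k+1\ge3$ with positive leading
coefficient. So that problem is solvable. Let $\Psi$ be the analytic continuation
of its solution from the upper sector, multiplied on the right by
$\left(\begin{smallmatrix}1&-1\\0&1\end{smallmatrix}\right)$ in the lower
half-plane. Then $\Psi$ satisfies (a)--(c).

\subsection{A local RH problem}

We apply Proposition \ref{prop:block} with $m=2$. Multiply $\psi$, and divide
$r_\pm$, by $\exp(\frac N2\int_0^x\Tr\cB_N)$. This makes $\cB_N$ traceless, with
$-\det\cB_N=\Delta_N+\bigO(\hbar)$. The bounds (c) now hold with
\[
 \phi(x)=\phi(\bar x)=\Re\int_0^x\sqrt\Delta,\qquad\Im x\ge0.
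\]
The columns $\eta_\pm=(-r_{\pm,2},r_{\pm,1})^T$ solve the same equation as $\psi$,
and $\det(\psi,\eta_\pm)=1$. Hence $\eta_+-\eta_-=\lambda\psi$ for a constant
$\lambda$. Parts (b), (c) and (e) of the proposition, at $x=0$, give
$|\lambda|=e^{o(N)}$. We multiply $\psi$ by $\lambda^{1/2}$ and $\eta_\pm$ by
$\lambda^{-1/2}$, and put $\Phi=(\psi,\eta_\pm)$ for $\pm\Im x>0$.

\subsubsection*{RH problem for $\Phi$:}
\begin{itemize}
\item[(a)] $\Phi$ is analytic in a fixed disk about $0$ cut along $\R$, and
$\det\Phi=1$.
\item[(b)] $\Phi_+=\Phi_-\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.
\item[(c)] $|\Phi e^{N\phi\sigma_3}|\le e^{o(N)}$.
\end{itemize}

The vector $\psi$ is a constant multiple of a real one, and $\eta_-(\bar x)$ is a
unimodular multiple of $\overline{\eta_+(x)}$. For real $x,x'$ near $0$,
\begin{equation}\label{Kpsi}
 \frac{\Gamma_N(x)}{\Gamma_N(x')}K_{n,N}(x,x')
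 =-e^{\bigO(|x-x'|)}\,\frac{\det(\psi(x),\psi(x'))}{2\pi i(x-x')}+\bigO(e^{-cN}).
\end{equation}

Condition (c) is too weak to determine the kernel, and we improve it in two steps.
Let $\Xi_N$ be the termwise primitive of the full series \eqref{Theta} for
$\sqrt{\Delta_N}$, with the term $e=-1$ omitted in the interior case. We extend
$\Re\Xi_N$ to the lower half-plane by symmetry. Since $\Delta_N$ is real,
$\Re\Xi_N=0$ on the part of $S_1$ that lies in the annulus of convergence.

\begin{lemma}\label{lem:annulus}
Fix $0<r_1<r_2$ small. Then
\[
 \Phi(x)\,e^{N\Re\Xi_N(x)\sigma_3}=\bigO(1)\qquad\text{for }r_1\le|x|\le r_2.
\]
In the interior case, moreover, $a_{-1,N}=\bigO(\hbar)$.
\end{lemma}

\begin{proof}
Let $x_*$ lie in the closed upper half of the annulus, and put
$\xi(x)=\int_{x_*}^x\sqrt{\Delta_N}$. Since $\Delta(x_*)\neq0$, Lemma
\ref{lem:block} gives near $x_*$
\[
 \psi=a_1v_1e^{-N\xi}+a_2v_2e^{N\xi},\qquad
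 \eta_+=b_1v_1e^{-N\xi}+b_2v_2e^{N\xi}.
\]
Here the $a_i,b_i$ are constants, the matrix $(v_1,v_2)$ and its inverse are
bounded, and $v_1,v_2$ are eigenvectors of $\cB_N$ up to $\bigO(\hbar)$. Write
$\phi_*=\phi(x_*)$. Condition (c) gives $|a_i|\le e^{-N\phi_*+o(N)}$ and
$|b_i|\le e^{N\phi_*+o(N)}$.

There are points near $x_*$ in the upper half-plane with $\phi<\phi_*$. For
$x_*\in S_1$ this holds because $\partial\phi/\partial(\Im x)=-\pi\rho$. Using (c)
at such a point we get $|b_1|\le e^{N\phi_*-cN}$. Then $\det\Phi=1$ gives
$|a_1b_2|\asymp1$. So close to $x_*$ the term with $b_2$ dominates $\eta_+$
exponentially.

If $x_*\notin S_1$, there are also nearby points with $\phi>\phi_*$, and in the
same way the term with $a_1$ dominates $\psi$. If $x_*\in S_1$, then $\cB_N(x_*)$
is real with non-real eigenvalues, and its eigenvectors are conjugate to each
other. Since $\psi(x_*)$ is a multiple of a real vector, $|a_1|\asymp|a_2|$. Also
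$\Re\xi\le0$ for $\Im x\ge0$ near such an $x_*$. In both cases we obtain, for
$\Im x\ge0$ near $x_*$,
\[
 |\psi|\asymp|a_1|e^{-N\Re\xi},\qquad|\psi||\eta_+|\asymp1.
\]
A finite covering shows that $\log|\psi|+N\Re\int\sqrt{\Delta_N}$ has bounded
oscillation on the upper half-annulus.

At $x_*\in S_1$, the vectors $\eta_+$ and $\eta_-$ have equal length and are
asymptotically parallel to the two different eigenvectors. Hence
$|\psi|=|\eta_+-\eta_-|\asymp|\eta_+|$, so that $|\psi(x_*)|\asymp1$. In the
interior case this applies to both $x_*=r_1$ and $x_*=-r_1$. The real part of
$\int\sqrt{\Delta_N}$ along the half-circle between them has modulus
$\pi|a_{-1,N}|$, so $a_{-1,N}=\bigO(\hbar)$. In both cases it follows that
\[
 \log|\psi|=-N\Re\Xi_N+\bigO(1),\qquad\log|\eta_+|=N\Re\Xi_N+\bigO(1).
\]
The lower half-annulus follows by symmetry.
\end{proof}

\subsection{Matching by the maximum principle}

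The series $\Xi_N$ contains negative powers of $x$, about which the hypothesis
\eqref{scaling} says nothing. The next lemma will control them.

\begin{lemma}\label{lem:max}
Let $\theta_N$ be phases of order $\kappa$ that converge to a phase. Let $f_N$ be
real conformal maps of a disk about $0$, with $f_N(0)=0$, that converge to a
conformal map. Put $S=I$ in the interior case and $S=\eps_N^{\sigma_3/4}$ in the
endpoint case, and define
\begin{gather*}
 \mathcal E_N(x)=\Phi(x)\,\Psi(f_N(x)/\eps_N;\theta_N)^{-1}S,\\
 M_N(r)=\max_{|x|=r}\bigl|N\Re\Xi_N(x)-\Re\theta_N(f_N(x)/\eps_N)\bigr|.
\end{gather*}
Then $\mathcal E_N$ is analytic in a fixed disk, and for fixed small $r$
\begin{equation}\label{EM}
 \log\max_{|x|=r}|\mathcal E_N(x)|=M_N(r)+\bigO(1).
\end{equation}
Consequently, for fixed small $r_1<r_2$,
\begin{equation}\label{mono}
 M_N(r_1)\le M_N(r_2)+\bigO(1).
\end{equation}
\end{lemma}

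\begin{proof}
The jumps of $\Phi$ and $\Psi$ agree, so $\mathcal E_N$ is analytic. By Lemma
\ref{lem:annulus} and condition (c) for $\Psi$, on $|x|=r$ we have
\[
 \mathcal E_N=U_1e^{-h\sigma_3}U_2,\qquad h=N\Re\Xi_N-\Re\theta_N(f_N/\eps_N),
\]
where $U_1,U_2$ are bounded and have determinant one. This gives \eqref{EM}, and
\eqref{mono} follows from the maximum principle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:univ}]
\emph{Step 1: Choice of $f_N$ and $\theta_N$.} The functions $\Theta_N$ converge to
$\Theta=\int_0^x\sqrt\Delta$ on a fixed disk. We can write
$\Theta=\theta^0\circ f$, where $\theta^0$ is a phase consisting of its leading
term only, and $f(x)=x+\bigO(x^2)$ is real and conformal.

Consider the map $(\tilde f,\tilde\theta)\mapsto\tilde\theta\circ\tilde f$. Here
$\tilde f$ is a bounded real analytic function on a small disk with
$\tilde f(0)=0$, and $\tilde\theta$ is a phase with the same leading term as
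$\theta^0$. The values are bounded real analytic functions multiplied by $ix$,
respectively by $x^{1/2}$. The derivative at $(f,\theta^0)$ is
\[
 (\dot f,\dot\theta)\mapsto(\theta^0)'(f)\,\dot f+\dot\theta\circ f.
\]
Expanding in powers of $f$, we see that it is an isomorphism. By the inverse
function theorem, $\Theta_N=\tilde\theta_N\circ f_N$ with $f_N\to f$. Put
$\theta_N(\zeta)=N\tilde\theta_N(\eps_N\zeta)$, so that
\[
 N\Theta_N(x)=\theta_N(f_N(x)/\eps_N).
\]
Since $f_N(\eps_N\zeta)/\eps_N\to\zeta$, hypothesis \eqref{scaling} gives
$\theta_N\to\theta$.

\emph{Step 2: Boundedness of $\mathcal E_N$.} For this choice, $M_N(r)$ is the
maximum of $N|\Re(\Xi_N-\Theta_N)|$ on $|x|=r$. The series $\Xi_N-\Theta_N$
contains only negative powers of $x$, respectively only negative odd powers of
$x^{1/2}$. In the variable $x$, respectively $x^{1/2}$, its real part is harmonic
outside a disk and vanishes at infinity. By symmetry its maximum modulus on a full
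circle is the corresponding value of $M_N/N$. The Schwarz lemma for harmonic
functions gives
\[
 M_N(9r)\le\tfrac4\pi\arctan(\tfrac13)\,M_N(r)\le\tfrac12M_N(r).
\]
Together with \eqref{mono} this yields $M_N(r)=\bigO(1)$. By \eqref{EM},
$\mathcal E_N$ is uniformly bounded on a fixed disk.

\emph{Step 3: The kernel.} Let $x=\eps_Nu$ and $x'=\eps_Nv$. Since
$\det\mathcal E_N=1$, Cauchy's estimate gives
\[
 S\,\mathcal E_N(x')^{-1}\mathcal E_N(x)\,S^{-1}=I+\bigO(\eps_N^{1/2}|u-v|).
\]
The vector $\psi(x)$ is the first column of
$\mathcal E_N(x)S^{-1}\Psi(f_N(x)/\eps_N;\theta_N)$. As a function of $u$, the
first column of $\Psi(f_N(\eps_Nu)/\eps_N;\theta_N)$ is analytic and converges
locally uniformly to that of $\Psi(u;\theta)$. Inserting this into \eqref{Kpsi}
gives \eqref{limit}.
\end{proof}

\section{Proofs of Theorems \ref{thm:merge} and \ref{thm:explicit}}

\begin{proof}[Proof of Theorem \ref{thm:merge}]
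The results of Section 2 hold for every convergent sequence of potentials. Hence
$\mu_1$ and $E$ are continuous in $\lambda$, and $E_N\to E$ uniformly for small
$\lambda$. Let $F_{N,\lambda}=\Theta_N'/i$. This is the analytic part of the
Laurent series of $\sqrt{\Delta_N}/i$, and it does not depend on the center of the
expansion. For small $\lambda$ and large $N$ it is close to $\pi$ times the
critical density. So it has a unique critical point $x_{N,\lambda}$ near $x_0$,
which is a minimum on the real line. The minimum value $m_N(\lambda)$ is continuous
in $\lambda$. As $N\to\infty$ it tends to the minimum $m(\lambda)$ of the analytic
part of $\sqrt\Delta/i$, where $\Delta$ now refers to the parameter $\lambda$.

For $\lambda>0$, the function $\sqrt\Delta/i$ is analytic in an upper half-disk and
equals $\pi\rho>0$ on its diameter. By reflection it equals its analytic part, so
$m(\lambda)>0$.

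Let $\lambda<0$. Then $\Delta$ has four zeros near $x_0$, among them the endpoints
$a<b$ of the gap. Non-real zeros have even multiplicity and come in conjugate
pairs, so all four zeros are real. Along the upper side of the real line, the
argument of $\sqrt\Delta/i$ changes by $\pi/2$ at each zero, counted with
multiplicity. Since $\rho\ge0$, the two middle zeros coincide and there is only one
gap. Thus
\[
 \sqrt\Delta/i=h(x)(x-\xi)\sqrt{(x-a)(x-b)},\qquad\xi\in[a,b],
\]
where $h$ is analytic, positive on $\R$, and bounded away from $0$ and $\infty$
uniformly in $\lambda$. Let $x_*=(a+b)/2$ and $l=(b-a)/2$. On a fixed circle the
last square root equals $x-x_*-l^2/(2(x-x_*))+\bigO(l^4)$. So the analytic part
takes the value $-\frac12h(x_*)l^2+\bigO(l^3)$ at $x_*$, and $m(\lambda)<0$ for
small $\lambda<0$.

By the intermediate value theorem there are $\lambda_N\to0$ with
$m_N(\lambda_N)=sN^{-2/3}$. With $x_N=x_{N,\lambda_N}$ we have
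$a_{0,N}=isN^{-2/3}$ and $a_{1,N}=0$, and Theorem \ref{thm:univ} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:explicit}]
Put $\delta_N=N^{-1}\eps_N^{-\nu}$ and $\sigma_N=\max(|E_N-E|,\delta_N)$. Then
$\sigma_N\to0$ and $N\sigma_N\to\infty$. Along a subsequence,
\[
 (E_N-E)/\sigma_N\to\dot E,\qquad(n/N-1)/\sigma_N\to\dot t.
\]
We claim that the differential $\dot\Omega=-\dot E\,dx/E_y=\dot E\,dy/E_x$ on the
normalization of $\Sigma$ equals $\dot t\,\Omega$.

By \eqref{EN}, $\dot E$ has degree less than $\deg V'$ in $x$ and less than $d$ in
$y$. Its coefficient of $x^{\deg V'-1}y^{d-1}$ is $-\dot t$ times the product of
the leading coefficients of $V'$ and $W'$. It follows that $\dot\Omega$ has at most
simple poles at infinity, with polar part $-\dot t\,dx/x$ on the graph of $Y$. It
is regular at smooth points of $\Sigma$. Since the genus is zero, the claim follows
once we exclude poles above the singular points.

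\emph{Step 1: The critical point.} Let $\dot y_1,\dot y_2$ be the values of
$\dot\Omega/dx$ on the two sheets. They are the limits of $(y_{i,N}-y_i)/\sigma_N$
away from $x=0$. Their sum is analytic at $0$, and
\[
 \tfrac12(\dot y_1-\dot y_2)=\lim\,(\sqrt{\Delta_N}-\sqrt\Delta)/\sigma_N.
\]
By Lemma \ref{lem:annulus} this function has no term $x^{-1}$. Let $\dot\Xi$ be its
termwise primitive. Apply Lemma \ref{lem:max} with $\theta_N=\theta^0$ and $f_N=f$,
so that $\theta_N(f_N/\eps_N)=N\Theta$. Dividing \eqref{mono} by $N\sigma_N$, we
find that $\max_{|x|=r}|\Re\dot\Xi|$ is non-decreasing in $r$. So $\dot\Xi$
contains no negative powers, and $\dot\Omega$ is regular above $(x_0,y_0)$.

\emph{Step 2: Non-real singular points.} By \eqref{char} and \eqref{charYN},
$E_N(x,Y_N(x))=\bigO(\hbar)$ locally uniformly off the real line. Hence
$(Y_N-Y)/\sigma_N\to\dot\Omega/dx$ on the graph of $Y$, away from the zeros of
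$E_y$. The functions $Y_N-Y$ are analytic off the real line, so the limit has no
poles there. Thus $\dot\Omega$ is regular on $\cX$ and its conjugate, and by
symmetry on $\cY$ and its conjugate. We call a branch exceptional if its center
lies in none of these four open sets.

By the adjacency rule of Section \ref{sec:sectors}, the closure of the union of
$\cX,\cY,\cL$ and their conjugates has only finitely many boundary points. Since
$E$ is irreducible, this closure is the whole normalization. We deduce that a
non-real point $(x,y)$ of $\Sigma$ carries at most one exceptional branch, and that
such a branch is smooth.
\begin{itemize}
\item If $x$ and $y$ are both non-real, an exceptional branch lies in $\cL$ or in
its conjugate. Two such branches, or one singular branch, would meet a nearby real
line in two points, contrary to Proposition \ref{prop:liquid}(b).
\item If $x$ is real and $\Im y>0$, then by Proposition \ref{prop:liquid}(c) an
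exceptional branch contains the sector of $\cX$ at $x$. Its sectors form the cycle
$(\cX\cL)$, so $x$ is a local parameter. The remaining cases are symmetric.
\end{itemize}
For every polynomial $F(x,y)$, the residues of $F\dot\Omega$ on the branches
through a given point add up to zero. Indeed, the sum of $F\dot E/E_y$ over the
corresponding roots is analytic in $x$. So $\dot\Omega$ cannot have a pole on a
single smooth branch only. This proves the claim.

\emph{Step 3: Conclusion.} If $\sigma_N/\delta_N$ were unbounded, we could arrange
that $\dot t=0$ and $|\dot E|=1$. Then $\dot\Omega=0$, so $\dot E$ would vanish on
$\Sigma$, which is impossible by its degree. Hence $\sigma_N=\bigO(\delta_N)$. As
$(n/N-1)/\delta_N\to L$, we obtain on a small circle
\[
 \sqrt{\Delta_N}=\sqrt\Delta+\delta_N\Bigl(\frac L2\,
 \frac{\Omega_1-\Omega_2}{dx}+o(1)\Bigr).
\]
Here $\Omega_1$ is the value of $\Omega$ on the graph of $Y$ over the upper
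half-plane and $\Omega_2$ its value on the other sheet. The expansion of
$\frac12(\Omega_1-\Omega_2)/dx$ at $0$ starts with $i\pi w$ in the interior case
and with $-\pi w\,x^{-1/2}$ in the endpoint case. Since $N\delta_N\eps_N^\nu=1$,
\eqref{scaling} holds with the stated $\theta$, and Theorem \ref{thm:univ} applies.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BEH} M. Bertola, B. Eynard, and J. Harnad, Duality, biorthogonal
polynomials and multi-matrix models, Comm. Math. Phys. 229 (2002).
\bibitem{B} P. Biane, On the free convolution with a semi-circular distribution,
Indiana Univ. Math. J. 46 (1997).
\bibitem{BI} P. Bleher and A. Its, Double scaling limit in the random matrix model:
the Riemann--Hilbert approach, Comm. Pure Appl. Math. 56 (2003).
\bibitem{BD} J. Breuer and M. Duits, Central limit theorems for biorthogonal
ensembles and asymptotics of recurrence coefficients, J. Amer. Math. Soc. 30
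(2017).
\bibitem{C} T. Claeys, Pole-free solutions of the first Painlev\'e hierarchy and
non-generic critical behavior for the KdV equation, Physica D 241 (2012),
arXiv:1107.0214.
\bibitem{CK} T. Claeys and A.B.J. Kuijlaars, Universality of the double scaling
limit in random matrix models, Comm. Pure Appl. Math. 59 (2006).
\bibitem{CKLW} T. Claeys, A.B.J. Kuijlaars, K. Liechty, and D. Wang, Propagation of
singular behavior for Gaussian perturbations of random matrices, Comm. Math. Phys.
362 (2018).
\bibitem{CKV} T. Claeys, A.B.J. Kuijlaars, and M. Vanlessen, Multi-critical unitary
random matrix ensembles and the general Painlev\'e II equation, Ann. of Math. 168
(2008), arXiv:math-ph/0508062.
\bibitem{CV} T. Claeys and M. Vanlessen, Universality of a double scaling limit
near singular edge points in random matrix models, Comm. Math. Phys. 273 (2007).
\bibitem{DDL} D. Dai, J.-H. Du, and C. Lu, Asymptotics of Hankel determinants for
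potentials with singular edge points, arXiv:2609.26412.
\bibitem{DKK} J.-M. Daul, V.A. Kazakov, and I.K. Kostov, Rational theories of 2D
gravity from the two-matrix model, Nuclear Phys. B 409 (1993).
\bibitem{DKMc} P. Deift, T. Kriecherbauer, and K.T-R McLaughlin, New results on the
equilibrium measure for logarithmic potentials in the presence of an external
field, J. Approx. Theory 95 (1998).
\bibitem{D} M. Duits, Painlev\'e kernels in Hermitian matrix models, Constr.
Approx. 39 (2014), arXiv:1302.1710.
\bibitem{DG} M. Duits and D. Geudens, A critical phenomenon in the two-matrix model
in the quartic/quadratic case, Duke Math. J. 162 (2013).
\bibitem{DGK} M. Duits, D. Geudens, and A.B.J. Kuijlaars, A vector equilibrium
problem for the two-matrix model in the quartic/quadratic case, Nonlinearity 24
(2011).
\bibitem{DHL} M. Duits, N. Hayford, and S.-Y. Lee, The Ising model coupled to 2D
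gravity: critical partition function, arXiv:2606.27125.
\bibitem{DKM} M. Duits, A.B.J. Kuijlaars, and M.Y. Mo, The Hermitian two matrix
model with an even quartic potential, Mem. Amer. Math. Soc. 217 (2012).
\bibitem{EMc} N.M. Ercolani and K.T-R McLaughlin, Asymptotics and integrable
structures for biorthogonal polynomials associated to a random two-matrix model,
Physica D 152--153 (2001).
\bibitem{E} B. Eynard, Large-$N$ expansion of the 2-matrix model, J. High Energy
Phys. (2003), no.~1, 051.
\bibitem{EM} B. Eynard and M.L. Mehta, Matrices coupled in a chain I. Eigenvalue
correlations, J. Phys. A 31 (1998).
\bibitem{G} A. Guionnet, First order asymptotics of matrix integrals; a rigorous
approach towards the understanding of matrix models, Comm. Math. Phys. 244 (2004),
arXiv:math/0211131.
\bibitem{GM} A. Guionnet and \'E. Maurel-Segala, Matrix models at low temperature,
arXiv:2210.05239.
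\bibitem{H} A. Hardy, Average characteristic polynomials of determinantal point
processes, Ann. Inst. H. Poincar\'e Probab. Statist. 51 (2015).
\bibitem{MS} A. Mart\'inez-Finkelshtein and G.L.F. Silva, Spectral curves,
variational problems and the Hermitian matrix model with external source, Comm.
Math. Phys. 383 (2021), arXiv:1907.08108.
\bibitem{M} A. Matytsin, On the large-$N$ limit of the Itzykson--Zuber integral,
Nuclear Phys. B 411 (1994).
\bibitem{WX} D. Wang and S.-X. Xu, Critical Hermitian matrix model with external
source and Boussinesq hierarchy, arXiv:2512.20343.
\bibitem{W} W. Wasow, Asymptotic Expansions for Ordinary Differential Equations,
Interscience, New York, 1965.
\end{thebibliography}

\end{document}
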